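\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\op}{\mathrm{op}}
\title[Hypercones with arbitrary stable topology]
{Harmonic Polynomials and Area-Minimizing Hypercones with Arbitrary Stable Topology}
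\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite complex, suitably suspended, is a homotopy retract of the link of a regular area-minimizing hypercone. This holds in every sufficiently large dimension, with density close to $2$. We also realize connected sums of products of spheres as links, with Betti numbers growing faster than any exponential in the dimension. The cones are obtained by deforming zero sets of harmonic polynomials.
\end{abstract}
\maketitle

\section{Introduction and main results}

Regular area-minimizing hypercones are the basic models for isolated singularities of area-minimizing hypersurfaces \cite{HS}. Such a cone in $\R^n$ is determined by its link, a smooth closed embedded minimal hypersurface $L\subset\Sph^{n-1}$. It is a natural problem to decide which topologies a link can have. The classical examples \cite{BDGG,Lawson,FK} have isoparametric links, whose total $\mathbb Z_2$-Betti number is at most $12$ \cite{Munzner}.

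Recently, Cui \cite{Cui1} proved that certain cones over Hsiang's minimal hyperspheres are area minimizing. Zhang \cite{Zhang} extended a construction of Lai and Wei \cite{LW} to several isoparametric inputs $P_i$, using the Gaussian limit of \cite{MMP}. In large dimensions this produces area-minimizing hypercones with links
$$
S^{2k-2}\times\prod_{i=1}^kP_i,\qquad S^1\times S^{2k-3}\times\prod_{i=1}^kP_i,\qquad S^1\times P_1,\qquad \Sigma_h\times S^d,
$$
where $\Sigma_h$ is a surface of large odd genus. This is the closest earlier work. All these links are products of spheres, surfaces and isoparametric hypersurfaces. In particular, none has odd torsion in its homology.

In this paper we replace the isoparametric inputs by an arbitrary finite complex. Recall that $Y$ is a \emph{homotopy retract} of $L$ if the identity of $Y$ factors through $L$ up to homotopy.

\begin{theorem}[Arbitrary input]\label{thm:main}
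Let $K$ be a finite simplicial complex. There are constants $n_0$ and $C$ such that, for every $n\geq n_0$, some smooth closed embedded minimal hypersurface $L_n\subset\Sph^{n-1}$ spans an area-minimizing hypercone and has the following properties:
\begin{enumerate}
\item[\textup{(a)}] an iterated suspension of $K$ is a homotopy retract of $L_n$;
\item[\textup{(b)}] $\sup|A_{L_n}|^2\leq Cn$, and the density of the cone tends to $2$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

Thus every finite abelian group is a direct summand of a homology group of a link, and every nontrivial stable cohomology operation on a finite complex occurs in a link. This already happens below any density bound greater than $2$. For comparison, topologically nontrivial regular area-minimizing hypercones have density greater than $\sqrt2$ \cite{IW}.

A simpler case of the construction gives explicit diffeomorphism types.

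\begin{theorem}[Connected sums]\label{thm:fermat}
For every $d\geq3$ and $N\geq N_0(d)$, there is a smooth closed embedded minimal hypersurface $L_{d,N}\subset\Sph^{2N-1}$ spanning an area-minimizing hypercone with
$$
L_{d,N}\cong\#^{(d-1)^N}\bigl(S^{N-1}\times S^{N-1}\bigr),\qquad \sup|A_{L_{d,N}}|^2\leq C_dN.
$$
The density of the cone tends to $\sqrt d$ as $N\to\infty$.
\end{theorem}

Theorem~\ref{thm:main} is a stable statement. It does not prescribe fundamental groups or reproduce the particular products of \cite{Zhang}. We do not know whether the suspension can be omitted; see Remark~\ref{rem:limit}.

We use no reduction to a profile of bounded dimension. Instead we continue a harmonic polynomial to a homogeneous function with minimal zero set, using derivative estimates that improve as the dimension grows. Several ingredients have earlier sources. The maximum principle in \S\ref{sec:construction} moves the direction of differentiation along with the point, as in Krylov's method of quasiderivatives \cite{Krylov}. Gaussian limits are used for minimal hypersurfaces, in a different way, in \cite{MMP,Zhang}. We study intersections of quadrics by Agrachev's method \cite{Agrachev}; that they can carry arbitrary torsion is known from Bosio and Meersseman \cite{BM}. Minimization follows from a subcalibration \cite{DP} with a radial multiplier, as for the algebraic cones in \cite{Cui2}.

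The paper is organized as follows. In \S\ref{sec:construction} we set up the continuation. In \S\ref{sec:gaussian} we compute its obstruction for quartics. In \S\ref{sec:topology} we find quartics with prescribed topology for which the obstruction vanishes. The area-minimizing assertions and the main theorems are proved in \S\ref{sec:minimizing}.

\section{The level-set construction}\label{sec:construction}

We seek the cone as the zero set of a function homogeneous of degree $d\geq3$. Fix $R\geq0$ and write
$$
X=(x,z)\in\R^R\times\C^N=\R^n,\qquad S=\sum_{i=1}^N\re z_i^d.
$$
Throughout, $N$ is large and the constants $C,c>0$ are independent of $N$.

\subsection{An adapted norm}

Set $\eps=N^{-1/(d-1)}$, $\Lambda=(N\eps)^{1/2}$ and
$$
\|X\|^{2d-2}=|x|^{2d-2}+\sum_i|z_i|^{2d-2},\qquad \rho^2=\|X\|^2+\Lambda^{-2}|X|^2.
$$
By H\"older's inequality and the convexity of $\|X\|^2$,
\begin{equation}\label{eq:norms}
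\|X\|\leq|X|\leq2\Lambda\|X\|,\qquad \|X\|\leq\rho\leq3\|X\|,\qquad \Delta\rho^2\geq4/\eps.
\end{equation}
We write $\|D^jg\|$ for the norm of the multilinear form $D^jg(X)$ with respect to $\|\cdot\|$. It dominates the Euclidean operator norm. The polynomials $\|X\|^{2d-2}$ and $\Lambda^{-2}|X|^2$ have multilinear forms of bounded norm. Hence $\|D^j\rho^r\|\leq C\rho^{r-j}$ for fixed $j,r$, and the same holds for the powers of $\|X\|$. For $u$ homogeneous of degree $d$, put
$$
\|u\|_*=\max_{0\leq j\leq d+2}\ \sup_{X\neq0}\ \rho^{j-d}\|D^ju\|.
$$

Let $\E$ be the standard Gaussian expectation. We write $g=\cO(a)$ if for each $r<\infty$ we have $(\E|g|^r)^{1/r}\leq C_ra$ for all large $N$. For example, $\rho^{\pm1}=\cO(\eps^{\mp1/2})$. For a homogeneous polynomial $Q$, let $\widehat Q=e^{-\Delta/2}Q$ be the Hermite polynomial with leading part $Q$. Integration by parts gives
\begin{equation}\label{eq:ibp}
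\E[\widehat Qg]=\E[Q(\partial)g].
\end{equation}
Define the polynomial $Tg(X)=\frac1{d!}(\E D^dg)[X,\ldots,X]$. By \eqref{eq:ibp}, $\widehat{Tg}$ is the Hermite component of $g$ of degree $d$.

\begin{definition}
A function $F\in C^{d+2}(\R^n\setminus\{0\})$, homogeneous of degree $d$, is \emph{$M$-admissible} if $|\nabla F|\geq M^{-1}\rho^{d-1}$ and
$$
|D^j\nabla F[v_1,\ldots,v_j]|\leq M\rho^{d-1-j}\|v_1\|\cdots\|v_j\|,\qquad 0\leq j\leq d+1.
$$
\end{definition}

Let $p(x)$ be a form of degree $d$ which is \emph{nonsingular}, meaning that $\nabla p\neq0$ on $\R^R\setminus\{0\}$. By H\"older's inequality, $p+S$ is admissible with $M$ independent of $N$. So is $p+S+u$ when $\|u\|_*$ is small.

With $\nu=\nabla F/|\nabla F|$ and an unknown number $\lambda$, we study
\begin{equation}\label{eq:main}
\Delta F=\theta f(F,\lambda),\qquad f(F,\lambda)=\nabla^2F(\nu,\nu)+\lambda\rho^{-2}F,\qquad 0\leq\theta\leq1.
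\end{equation}
At $\theta=1$ this reads $|\nabla F|\dv\nu=\lambda\rho^{-2}F$, so the cone $\{F=0\}$ is minimal. Admissibility and \eqref{eq:norms} give
\begin{equation}\label{eq:symbol}
\begin{aligned}
\|D^jF\|&\leq C\Lambda\rho^{d-j}&&(j\leq d+2),\\
\|D^j(\nabla^2F(\nu,\nu))\|&\leq C\rho^{d-2-j}&&(j\leq d).
\end{aligned}
\end{equation}

\subsection{The derivative estimate}

\begin{proposition}[Polynomial approximation]\label{prop:estimate}
Let $F$ be $M$-admissible and solve \eqref{eq:main} with $\theta<1$ and $|\lambda|\leq M_1/\Lambda$. Then $\|F-TF\|_*\leq C\eps$, where $C$ is independent of $\theta$.
\end{proposition}

\begin{proof}
By elliptic regularity $F$ is smooth away from the origin. Fix $j\in\{d+1,d+2\}$, and let $m_j$ be the maximum of $|D_v^jF(X)|\rho(X)^{j-d}\|v\|^{-j}$. By homogeneity it is attained at a pair $(X,v)$ with $\rho(X)=\|v\|=1$. Replacing $F$ by $-F$ if necessary, we may assume that
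$$
\psi(X',v')=D_{v'}^jF(X')-m_j\rho(X')^{d-j}\|v'\|^j
$$
attains its maximum $0$ there. In particular $|\nabla D_v^jF(X)|\leq Cm_j$. Together with admissibility this gives, at $X$,
\begin{equation}\label{eq:nu}
|D_v^i\nu|\leq C\quad(i<j),\qquad |D_v^j\nu|\leq C(1+m_j).
\end{equation}

Put $\mathsf s=I-(1-\sqrt{1-\theta})\,\nu\otimes\nu$ and $\dot{\mathsf s}=D_v\mathsf s$. The matrix $\dot{\mathsf s}$ has bounded norm and rank at most two. Equation \eqref{eq:main} says $\tr(\mathsf s^2\nabla^2F)=\theta\lambda\rho^{-2}F$. Let $\mathcal D$ be the sum of the second derivatives at $(X,v)$ in the directions $(\mathsf se_\alpha,\dot{\mathsf s}e_\alpha)$, where $(e_\alpha)$ is an orthonormal basis. Then
\begin{align*}
\mathcal D(D_{v'}^jF)={}&\tr(\mathsf s^2\nabla^2D_v^jF)+j\tr\bigl(D_v(\mathsf s^2)\nabla^2D_v^{j-1}F\bigr)\\
&+j(j-1)\tr(\dot{\mathsf s}^2\nabla^2D_v^{j-2}F).
\end{align*}
The last term is bounded. The first two are the leading terms in the Leibniz expansion of $D_v^j\tr(\mathsf s^2\nabla^2F)$, and this derivative is bounded by \eqref{eq:symbol} and $|\lambda|\Lambda\leq M_1$. The other terms of the expansion are multiples of $\tr(D_v^i(\mathsf s^2)\nabla^2D_v^{j-i}F)$ with $i\geq2$. In these, the first factor has trace norm at most $C(1+m_j)$ by \eqref{eq:nu}, and the second has bounded operator norm. Therefore
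$$
\mathcal D(D_{v'}^jF)\geq-C(1+m_j).
$$
On the other hand, $\mathsf s^2-I$ and $\dot{\mathsf s}$ have bounded rank and $j>d$, so \eqref{eq:norms} gives
$$
\mathcal D(\rho^{d-j}\|v'\|^j)\leq\Delta\rho^{d-j}+C\leq-2/\eps+C.
$$
Since $\mathcal D\psi\leq0$, we conclude that $m_j\leq C\eps$. By polarization, $\|D^jF\|\leq C\eps\rho^{d-j}$ for $j=d+1,d+2$.

The tensor $D^dF$ is homogeneous of degree zero. Any two points on the unit sphere of a normed space are joined on that sphere by a planar arc of length at most $4$. Hence $D^dF$ has oscillation at most $C\eps$, and $\|D^d(F-TF)\|\leq C\eps$. Euler's identity gives the bounds for the lower derivatives.
\end{proof}

\subsection{Continuation}

Let $G_N$ be generated by the permutations of the $z_i$, their individual conjugations, and their individual multiplications by $d$th roots of unity. We work in a Banach space $\mathcal X$ of $C^{d+2}$ functions homogeneous of degree $d$, with one of two symmetry conditions:
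\begin{enumerate}
\item[(F)] $R=0$, $F$ is $G_N$-invariant, and $F(e^{i\pi/d}z)=-F(z)$;
\item[(Q)] $d=4$, and $F$ is invariant under $\Gamma\times G_N$ for a fixed compact group $\Gamma\subset O(R)$.
\end{enumerate}
In case (F), every polynomial in $\mathcal X$ is a multiple of $S$. Let $\mathcal H\subset\mathcal X$ be the space of harmonic polynomials, and let $\Pi$ be the projection onto $\mathcal H$ in $L^2(\Sph^{n-1})$. Let $\mathcal P\subset\mathcal H$ be the affine hyperplane on which the coefficient of $S$ is $1$.

Fix $M,M_1,\delta>0$. Let $B\subset\mathcal P\times\R$ be a bounded open set such that $|\lambda|\leq M_1/\Lambda$ and $P+u$ is $M$-admissible whenever $(P,\lambda)\in\overline B$ and $\|u\|_*\leq\delta$. A \emph{constrained solution} is a triple $(P,u,\lambda)$ in this range, with $u\in\mathcal X$ and $\Pi u=0$, such that $P+u$ solves \eqref{eq:main} for some $\theta\in(0,1)$.

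\begin{lemma}[Continuation]\label{lem:continuation}
\textup{(a)} Every constrained solution satisfies $\Pi f(P+u,\lambda)=0$ and $\|u\|_*\leq C\eps$.

\textup{(b)} Suppose that no constrained solution has $(P,\lambda)\in\partial B$. Suppose also that $(P,\lambda)\mapsto\Pi f(P,\lambda)$ has no zero on $\partial B$ and has nonzero degree on $B$. Then \eqref{eq:main} with $\theta=1$ has a solution which is a $C^{d+1}$ limit of constrained solutions.
\end{lemma}

\begin{proof}
(a) On the sphere, $\Delta F=\Delta_{\Sph}F+d(n+d-2)F$. So $\Pi\Delta F=0$, which gives the first assertion. For the second, Proposition~\ref{prop:estimate} leaves only $Tu$ to be estimated. By \eqref{eq:ibp}, $Tu$ is orthogonal to the harmonic polynomials, so it is divisible by $|X|^2$. In case (F) it therefore vanishes. In case (Q), write $Tu=|X|^2h$ and
$$
g:=\Delta Tu=(2n+8)h+|X|^2\Delta h.
$$
We also have $g=\frac12(\E D^2\Delta F)[X,X]$, so $\|D^2g\|\leq C$ by \eqref{eq:symbol}. Hence $(4n+8)|\Delta h|=|\Delta g|=2|\E g|\leq C/\eps$. Thus $|\Delta h|\leq C\Lambda^{-2}$ and $\|D^2h\|\leq C/n$. It follows that $\|Tu\|_*\leq C\Lambda^2/n\leq C\eps$.

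(b) Fix $N$ and $\theta_1<1$. For $0\leq\theta\leq\theta_1$, regard $\mathcal Lw=\Delta w-\theta\nabla^2w(\nu,\nu)$, acting on $d$-homogeneous functions, as a uniformly elliptic operator on the sphere. For a large constant $c_N$, the operator $\mathcal L-c_N$ is invertible by the maximum principle. With $F=P+u$, set
\begin{align*}
\Psi_\theta(P,u,\lambda)&=(\mathcal L-c_N)^{-1}\bigl(\Delta F-\theta f-(1-\theta)\Pi f\bigr)\\
&=F+(\mathcal L-c_N)^{-1}\bigl(c_NF-\theta\lambda\rho^{-2}F-(1-\theta)\Pi f\bigr).
\end{align*}
Identify $\mathcal P\times\R$ affinely with $\mathcal H$. By the Schauder estimates, $\Psi_\theta$ is a compact perturbation of the identity of $\mathcal X$.

For $\theta>0$ its zeros are constrained solutions. At $\theta=0$ they satisfy $u=0$ and $\Pi f(P,\lambda)=0$. By (a) and the hypotheses, no zero lies on the boundary of $B\times\{\|u\|_*<\delta\}$. At $\theta=0$ we may deform $f(P+u,\lambda)$ to $f(P,\lambda)$ without changing the zeros. The resulting map is the product of a linear isomorphism in $u$ and a positive multiple of $\Pi f(P,\lambda)$. So the Leray--Schauder degree is nonzero, and constrained solutions exist for all $\theta\in(0,1)$. Let $\theta\to1$ and apply the Arzel\`a--Ascoli theorem.
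\end{proof}

\begin{proposition}\label{prop:fermat}
In case \textup{(F)}, for large $N$, equation \eqref{eq:main} with $\theta=1$ has a solution $F=S+u$ with $|\lambda|\leq C/\Lambda$ and $\|D^ju\|\leq C\eps\rho^{d-j}$ for $j\leq d+1$.
\end{proposition}

\begin{proof}
Take $\delta$ small and $B=\{S\}\times\{|\lambda|<M_1/\Lambda\}$. Let $F=S+u$ be either $S$ or a constrained solution, and put $g=\nabla^2F(\nu,\nu)$. By symmetry $Tg=aS$ for a number $a$. By \eqref{eq:symbol}, $\|D^dTg\|\leq C\E\rho^{-2}\leq C\eps$. Evaluating at $z=(1,\ldots,1)$ gives $|a|N\leq C\eps^{1-d/2}=C\Lambda$. Hence
$$
|\E[Sg]|=|a|\,\E S^2\leq C\Lambda,
$$
with $C$ independent of $M_1$. On the other hand,
$$
\E[S^2\rho^{-2}]\geq(\E|S|)^2/\E\rho^2\geq c\Lambda^2,\qquad \E[Su\rho^{-2}]=O(\eps^{1/2}\Lambda^2).
$$
So for large $M_1$, and then large $N$, the number $\E[Sf]$ has the sign of $\lambda$ on $\partial B$. Lemma~\ref{lem:continuation} applies.
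\end{proof}

\section{Gaussian balancing for quartics}\label{sec:gaussian}

We now treat case (Q), where $\eps=N^{-1/3}$ and $\Lambda=N^{1/3}$. The condition $\Pi f=0$ has a limit as $N\to\infty$ which involves only the variables $x$. Write $\Delta_\infty g=\nabla^2g(\nabla g,\nabla g)$, and let $\mathcal Q$ be the space of $\Gamma$-invariant quartic forms on $\R^R$.

\begin{definition}
For $\mu>0$ define $\mathcal B_\mu:\mathcal Q\to\mathcal Q^*$ by
$$
\mathcal B_\mu(p)q=\E\bigl[\widehat q\,(\Delta_\infty\widehat p-\mu\widehat p)\bigr].
$$
A quartic is \emph{balanced} if it is a zero of some $\mathcal B_\mu$ at which the differential is invertible.
\end{definition}

Since $\mathcal B_{t^2\mu}(tp)=t^3\mathcal B_\mu(p)$, we can prescribe $\mu$ by rescaling $p$. We normalize it to be $\mu_0=23040$.

\begin{theorem}[Transfer]\label{thm:transfer}
Let $p_*$ be a nonsingular balanced quartic. For large $N$, equation \eqref{eq:main} with $\theta=1$ has a solution $F$ with $|\lambda|\leq C/\Lambda$ and
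$$
|\nabla(F-p_*-S)|\leq\tfrac12|\nabla(p_*+S)|.
$$
It is a $C^5$ limit of $M$-admissible functions, with $M$ independent of $N$. Moreover, $F-S$ and its gradient are $\cO(N^{2/5})$.
\end{theorem}

\subsection{Coordinates for the obstruction}

Put $\tau=|z|^2/(2N)=1+\cO(N^{-1/2})$. The invariant quartics are spanned by $\mathcal Q$, $S$, $\sum|z_i|^4$ and the multiples of $|z|^2$. Thus $\mathcal P$ consists of the polynomials $P=H_p+P_1$, where $p\in\mathcal Q$, $\beta\in\R$ and
\begin{gather*}
H_p=p-\frac\tau2\Delta p+\frac{N\tau^2}{8(N+1)}\Delta^2p,\\
P_1=S+\beta\Bigl(\sum_i|z_i|^4-\frac2{N+1}|z|^4\Bigr).
\end{gather*}
With $\rho_0^2=(48N)^{1/3}+2N^{1/3}$, write
$$
\lambda=-\frac{\mu\rho_0^2}{768N},\qquad\beta=N^{-1/10}\beta'.
$$
Let $B$ be the set $|p-p_*|<\delta$, $|\mu-\mu_0|<\delta$, $|\beta'|<1$. We have $\|H_p-p\|_*\leq C\eps$. The polynomial multiplying $\beta$ satisfies the upper bounds in the definition of admissibility, because $\Lambda^3=N$. So for small $\delta$ the assumptions preceding Lemma~\ref{lem:continuation} hold, and so does the gradient inequality in Theorem~\ref{thm:transfer}.

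For $\zeta\in\C$ put $t=|\zeta|^2$, $s=\re\zeta^4$ and $\ell=t^2-8t+8$, the Hermite polynomial with leading part $|\zeta|^4$. Let $S_1=\sum\ell(z_i)$, and define
$$
\mathcal F(F,\lambda)=768\Bigl(\bigl(N\E[\widehat q(x)f]\bigr)_{q\in\mathcal Q},\ \E[Sf],\ N^{1/10}\E[S_1f]\Bigr).
$$
These are linear coordinates for $\Pi f$. Indeed, $f$ is homogeneous of degree two. For a quadratic form $h$, \eqref{eq:ibp} and Euler's identity therefore give
$$
\E\bigl[\widehat{|X|^2h}\,f\bigr]=\E[\Delta(h(\partial)f)]=\E[X\cdot\nabla(h(\partial)f)]=0.
$$
Among invariant quartics, both $\mathcal H$ and $\mathcal Q\oplus\R S\oplus\R\sum|z_i|^4$ are complements of the multiples of $|X|^2$, which proves the claim.

\begin{lemma}[Gaussian limit]\label{lem:limit}
Uniformly on $\overline B$, as $N\to\infty$,
\begin{equation}\label{eq:limit}
\mathcal F(P,\lambda)\longrightarrow\bigl(\mathcal B_\mu(p),\ 192(\mu_0-\mu),\ 64(73728-\mu)\beta'\bigr).
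\end{equation}
\end{lemma}

\begin{proof}
We use that $N^{-1}\sum g(z_i)=\E g+\cO(N^{-1/2})$ for a polynomial $g$. We also use that $|\nabla P|$ and $|\nabla P_1|$ are at least $c|z|^3/N$, so that their inverses are $\cO(N^{-1/2})$. Put
$$
\pi=s+\beta\ell,\qquad\sigma=\E|\nabla\pi|^2,\qquad c_0=\E[\Delta_\infty\pi]/\sigma,\qquad e=\nabla P_1/|\nabla P_1|.
$$
Then $P_1=\sum\pi(z_i)+\cO(1)=\cO(N^{1/2})$.

Let $\pi_\tau=s+\beta(t^2-\frac{8N\tau}{N+1}t)$, with $\tau$ held fixed when differentiating. The $i$th component of $\nabla P_1$ is $\nabla\pi_\tau(z_i)$. The Hessian of $P_1$ is the block diagonal matrix $(\nabla^2\pi_\tau(z_i))_i$ minus $\frac{16\beta}{N+1}z\otimes z$. Since $z\cdot\nabla P_1=4P_1$,
$$
\nabla^2P_1(e,e)=\frac{\sum_i\Delta_\infty\pi_\tau(z_i)}{\sum_i|\nabla\pi_\tau(z_i)|^2}+\cO(N^{-1}).
$$

Next, let $b=\partial_\tau H_p$, which has degree at most two in $x$. Then $\nabla_zH_p=bz/N$. Moreover, $H_p$ and its $x$-derivatives differ from those of $\widehat p$ by $\cO(N^{-1/2})$. Using $\nabla^2P_1z=3\nabla P_1$, we get
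\begin{align*}
|\nabla P|^2&=|\nabla P_1|^2+|\nabla\widehat p|^2+\cO(N^{-1/2}),\\
\Delta_\infty P&=\Delta_\infty P_1+\Delta_\infty\widehat p+\frac{7b}N|\nabla P_1|^2+\cO(N^{-1/2}).
\end{align*}
Finally, $\omega=\rho_0^2\rho^{-2}$ and $\omega_1=\omega(0,z)$ satisfy $\omega=1+\cO(N^{-1/2})$ and $\omega-\omega_1=\cO(N^{-1})$. Combining these expansions,
\begin{equation}\label{eq:fP}
f(P,\lambda)=f_1(z)+\frac{7b}N+\frac{\Delta_\infty\widehat p-c_0|\nabla\widehat p|^2}{N\sigma}-\frac{\mu\widehat p}{768N}+\cO(N^{-3/2}),
\end{equation}
where $f_1=\nabla^2P_1(e,e)-\mu\omega_1P_1/(768N)$. Linearizing in $\tau$ and in the empirical means gives, for a bounded constant $c_1$,
\begin{equation}\label{eq:f1}
\begin{gathered}
f_1=c_0+c_1(\tau-1)+\frac1N\sum_ig(z_i)+\cO(N^{-1}),\\
g=\frac{\Delta_\infty\pi-c_0|\nabla\pi|^2}{\sigma}-\frac{\mu\pi}{768}.
\end{gathered}
\end{equation}
By orthogonality of Hermite polynomials,
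$$
\E[Sf]=\E[sg]+O(N^{-1/2}),\qquad\E[S_1f]=\E[\ell g]+O(N^{-1/2}).
$$

It remains to compute in the plane. We have $|\nabla s|^2=16t^3$, $\nabla s\cdot\nabla t=8s$ and $|\nabla t|^2=4t$, so
$$
\Delta_\infty\pi=192t^2s+\beta(448t^4-1792t^3+128s^2)+O(\beta^2).
$$
The angular mean of $s^2$ is $t^4/2$, and
$$
\E t^k=2^kk!,\qquad\E[\ell t^k]=4k(k-1)2^kk!.
$$
Hence $\E s^2=192$, $\E[t^2s^2]=\mu_0$ and $\E\ell^2=64$. Up to $O(\beta^2)$, we also find $\sigma=768$, $c_0=144\beta$ and $\E[\ell\Delta_\infty\pi]=64\cdot115200\beta$. Since $\E[\ell|\nabla s|^2]=64\cdot288$,
\begin{align*}
768\,\E[sg]&=192(\mu_0-\mu)+O(\beta),\\
768\,\E[\ell g]&=64(115200-144\cdot288-\mu)\beta+O(\beta^2).
\end{align*}
These are the last two components of \eqref{eq:limit}. The first follows from \eqref{eq:fP}, because $\widehat q$ is orthogonal to $f_1$ and $b$, and $c_0\to0$.
\end{proof}

\subsection{The effect of the correction}

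\begin{lemma}\label{lem:correction}
For constrained solutions, $\mathcal F(P+u,\lambda)-\mathcal F(P,\lambda)\to0$ uniformly as $N\to\infty$.
\end{lemma}

\begin{proof}
Write $f=f(P+u,\lambda)$ and $\nu_P=\nabla P/|\nabla P|$. Then $f-f(P,\lambda)$ is the sum of
\begin{align*}
I_1&=\nabla^2u(e,e),&I_2&=\nabla^2u(\nu,\nu)-\nabla^2u(e,e),\\
I_3&=\nabla^2P(\nu,\nu)-\nabla^2P(\nu_P,\nu_P),&I_4&=-\frac{\mu\omega u}{768N}.
\end{align*}
By Lemma~\ref{lem:continuation}(a), $u=\cO(N^{1/3})$ and $\|\nabla^2u\|_\op=\cO(1)$. The formulas in the preceding proof give $\|e\|=\cO(N^{-1/3})$ and $\|\nabla^2P\|_\op=\cO(N^\kappa)$ for every $\kappa>0$. They also give
\begin{equation}\label{eq:normals}
\nu_P=e+\xi+\cO(N^{-1}),\qquad\xi=(\nabla_xP/|\nabla P|,0)=\cO(N^{-1/2}).
\end{equation}
Moreover, $|\nu-\nu_P|\leq2|\nabla u|/|\nabla P|$.

Below, $\|\cdot\|_2$ is the Gaussian $L^2$ norm, with the Hilbert--Schmidt norm on matrices. The symbol $\lesssim$ allows a factor $C_\kappa N^\kappa$ for every $\kappa>0$ and an additive error $N^{-10}$. All the functions involved are $\cO(N^C)$. So, by Markov's and H\"older's inequalities, a factor $\cO(a)$ in an integral may be replaced by $a$ in an estimate with $\lesssim$.

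\emph{Step 1: $L^2$ bounds.} Let $\E_x$ denote expectation in $x$ alone, put $g^\circ=g-\E_xg$, and set
$$
U=\|\nabla u\|_2+\|\nabla^2u\|_2,\qquad U^\circ=\|u^\circ\|_2+\|\nabla u^\circ\|_2+\|\nabla^2u^\circ\|_2.
$$
By homogeneity, $(\Delta-X\cdot\nabla+4)u=\theta f$. So the Hermite components satisfy $(4-k)u_k=\theta f_k$.

The component $u_4$ has leading part $Tu=|X|^2h$, and $\Delta u_4=\theta f_2$. In the inner product $\langle Q,Q'\rangle=\E[\widehat Q\widehat{Q'}]$, multiplication by $|X|^2$ is adjoint to $\Delta$. Therefore
$$
2n\|\widehat h\|_2^2\leq\|u_4\|_2^2=\E[\widehat h\,\Delta u_4]\leq\|\widehat h\|_2\|f_2\|_2,
$$
and $\|u_4\|_2\leq n^{-1/2}\|f_2\|_2$. Now $\|\nabla u\|_2^2=\sum k\|u_k\|_2^2$ and $\|\nabla^2u\|_2^2=\sum k(k-1)\|u_k\|_2^2$, and $\E_x$ commutes with the Hermite projections. We obtain
$$
U\leq C\|f-\E f\|_2,\qquad U^\circ\leq C\|f^\circ\|_2+CN^{-1/2}\|f-\E f\|_2.
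$$

We have $|I_1|\leq C\eps\rho^2\|e\|^2$, so $I_1$ and $I_4$ are $\cO(N^{-2/3})$. Also $\|I_2\|_2+\|I_3\|_2\lesssim N^{-1/2}U$. By \eqref{eq:fP} and \eqref{eq:f1}, $f(P,\lambda)$ has standard deviation $O(N^{-1/2})$, and $\|f(P,\lambda)^\circ\|_2=O(N^{-1})$. After absorbing the term containing $U$, we get in turn
\begin{equation}\label{eq:L2}
U\leq CN^{-1/2},\qquad\|f-f(P,\lambda)\|_2\leq CN^{-2/3},\qquad U^\circ\leq CN^{-2/3}.
\end{equation}
Since $S,S_1=\cO(N^{1/2})$, the last two components of $\mathcal F$ change by $O(N^{1/10-1/6})$.

\emph{Step 2: the first component.} We must show that $\E[\widehat qI_i]=o(N^{-1})$ for each $i$. The vector $e$ is independent of $x$. So \eqref{eq:ibp} in the variables $x$ and the bound on $D^6u$ give
$$
|\E[\widehat qI_1]|\leq C\eps\,\E[\rho^{-2}\|e\|^2]\leq CN^{-4/3}.
$$
Next, $I_2=\nabla^2u(\nu-e,\nu+e)$ and $\nabla^2u(\xi,\cdot)=\nabla^2u^\circ(\xi,\cdot)$. By \eqref{eq:normals} and \eqref{eq:L2},
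$$
|\E[\widehat qI_2]|\lesssim N^{-1/2}U^\circ+N^{-1}U+N^{-1/2}U^2\lesssim N^{-7/6}.
$$
Taylor expansion gives
\begin{gather*}
|I_3-Y\cdot\nabla u|\leq C\|\nabla^2P\|_\op|\nabla u|^2/|\nabla P|^2,\\
Y=2\bigl(\nabla^2P\nu_P-\nabla^2P(\nu_P,\nu_P)\nu_P\bigr)/|\nabla P|.
\end{gather*}
Let $Y_1$ be the same expression formed from $P_1$. Then $Y_1=\cO(N^{\kappa-1/2})$. Also $Y-Y_1=\cO(N^{\kappa-1})$, by \eqref{eq:normals} and $\nabla^2H_p\,e=\cO(N^{-1})$. The function $Y_1\cdot\nabla\E_xu$ depends only on $z$, so it is orthogonal to $\widehat q$. Hence
$$
|\E[\widehat qI_3]|\lesssim N^{-1/2}U^\circ+N^{-1}U+N^{-1}U^2\lesssim N^{-7/6}.
$$
Finally, $\omega u=\omega_1\E_xu+\omega_1u^\circ+\cO(N^{-2/3})$, and the first term depends only on $z$. So $|\E[\widehat qI_4]|\leq CN^{-5/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
For small $\delta$, the limit map in \eqref{eq:limit} has exactly one zero in the closed parameter set, namely $(p_*,\mu_0,0)$. This zero is nondegenerate, since $p_*$ is balanced and $73728\neq\mu_0$. By Lemmas~\ref{lem:limit} and~\ref{lem:correction}, the hypotheses of Lemma~\ref{lem:continuation}(b) hold for large $N$. The last assertion follows from $F-S=H_p+(P_1-S)+u$, with $|\beta|\leq N^{-1/10}$ and the bounds on $u$.
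\end{proof}

\section{Balanced quartics with prescribed topology}\label{sec:topology}

We construct the quartics to which Theorem~\ref{thm:transfer} will be applied. A \emph{stable retract} is a space that becomes a homotopy retract after both spaces are suspended sufficiently often.

\begin{proposition}\label{prop:seed}
For every nonempty finite simplicial complex $K$, there is a nonsingular balanced quartic $p_*$ on some $\R^R$ such that an iterated suspension of $K$ is a stable retract of $\{p_*>0\}$. The parity of $R$ can be prescribed.
\end{proposition}

Let $K$ have vertices $1,\ldots,r$ and maximal faces $J_1,\ldots,J_l$. We shall choose first $k\geq r$, and then a large multiple $m$ of $2^r$. Let $m'\in\{m,m+1\}$. A point $x\in\R^R$ consists of vectors $x_1,\ldots,x_r\in\R^m$, matrices $y_1,\ldots,y_l\in\R^{m\times k}$ and a vector $w\in\R^{m'}$. The choice of $m'$ determines the parity of $R$. Define
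$$
Q(x)=(y_j^Tx_i)_{j\leq l,\ i\in J_j},\qquad p_0=|w|^4+\sum_i|x_i|^4+\frac1k\sum_j|y_j|^4-2|Q|^2,
$$
and let $Z=\{Q=0\}\cap\Sph^{R-1}$.

\subsection{A quartic from Gram matrices}

\begin{lemma}\label{lem:threshold}
If $k$ is large, then for all $m\geq r$ the quartic $p_0$ is nonsingular and $\{p_0>0\}\simeq Z$.
\end{lemma}

\begin{proof}
After rescaling the $y_j$, we have $p_0=h-2\sqrt k\,|Q|^2$ with $h=|w|^4+\sum|x_i|^4+\sum|y_j|^4$. Consider a critical point of $\phi=|Q|^2/h$ with value $c>0$. There $w=0$ and
$$
\sum_{i\in J_j}x_ix_i^Ty_j=2c|y_j|^2y_j.
$$
So the columns of each $y_j$ lie in the span of the $x_i$. Using $O(m)\times O(k)^l$, we can move the point into the subspace corresponding to $m=k=r$. On that subspace $\phi$ is a fixed rational function, and it has finitely many critical values.

Choose $k$ so that $(2\sqrt k)^{-1}$ is smaller than all the positive ones. Then $p_0$ is nonsingular. By \L ojasiewicz's theorem \cite{Loj}, the gradient flow of $\phi$ on the sphere retracts $\{\phi<(2\sqrt k)^{-1}\}$ onto $Z$.
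\end{proof}

Fix such a $k$. Let $\Gamma_0=\{\pm1\}^r\times O(k)^l$ act on $V=\R^r\oplus(\R^k)^l$, and let $\Gamma=O(m)\times O(m')\times\Gamma_0$.

\begin{lemma}\label{lem:balanced}
For large $m$ there is a balanced quartic $p_*$ that is joined to $p_0$ by a path of nonsingular quartics.
\end{lemma}

\begin{proof}
Let $\mathcal S=\operatorname{Sym}^2V\oplus\R$, with the trace inner product. Let $G(x)\in\mathcal S$ consist of the Gram matrix of the columns of $(x_1,\ldots,y_l)$ and the number $|w|^2$. Let $\mathcal A$ be the space of self-adjoint $\Gamma_0$-equivariant endomorphisms of $\mathcal S$. For $m\geq\dim V$, the classical invariant theory of $O(m)$ shows that
$$
a\longmapsto p_a=\frac1{2m}\langle G,aG\rangle
$$
is an isomorphism $\mathcal A\to\mathcal Q$. The space $\mathcal A$ does not depend on $m$.

As $m\to\infty$, the vector $\xi=(G-\E G)/\sqrt{2m}$ converges with all moments to a standard Gaussian vector in $\mathcal S$. The products $\nabla\xi_\alpha\cdot\nabla\xi_\beta$ equal $2\delta_{\alpha\beta}$, and $\widehat p_a$ equals $\langle\xi,a\xi\rangle-\tr a$, in both cases up to affine functions of $\xi$ with coefficients $O(m^{-1/2})$. The second statement holds because $\widehat p_a$ is $\langle\xi,a\xi\rangle$ minus its orthogonal projection onto the affine functions of $\xi$. Since $\Delta_\infty g=\frac12\nabla g\cdot\nabla|\nabla g|^2$, the polynomial $\Delta_\infty\widehat p_a$ in $\xi$ converges to $32\langle\xi,a^3\xi\rangle$. Hence, coefficientwise as polynomials on $\mathcal A\times\mathcal A$,
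$$
\mathcal B_{32}(p_a)p_b\longrightarrow64\tr\bigl(b(a^3-a)\bigr).
$$

The representation $\mathcal S$ is the sum of a trivial part and pairwise inequivalent irreducible parts. The latter are the traceless diagonal blocks and the off-diagonal blocks. Let $a_0$ be $1$ on the trivial part, $-1$ on the blocks $y_j^Tx_i$ with $i\in J_j$, and $0$ elsewhere. Then $2mp_{a_0}=p_0$ and $a_0^3=a_0$. Moreover, $a_0$ commutes with every element of $\mathcal A$. So the differential of $a\mapsto a^3-a$ at $a_0$ is $b\mapsto(3a_0^2-1)b$, which is invertible. The implicit function theorem gives balanced quartics $p_{a_m}$ with $a_m\to a_0$.

Finally, $\nabla p_a(x)=0$ exactly when the matrix product $G\,(aG)$ vanishes. Here $G$ ranges over the positive semidefinite cone, whatever the value of $m\geq\dim V$. Nonsingularity is therefore an open condition on $a$ that does not depend on $m$.
\end{proof}

\subsection{The intersection of quadrics}

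The two lemmas give $\{p_*>0\}\simeq Z$. The next lemma thus completes the proof of Proposition~\ref{prop:seed}.

\begin{lemma}
If $m$ is a large multiple of $2^r$, then an iterated suspension of $K$ is a stable retract of $Z$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the target space of $Q$, and let $n_1=\dim\mathcal W$. Its elements are the $r\times kl$ matrices whose $(i,j)$ block, of size $1\times k$, vanishes unless $i\in J_j$. We take $m>n_1$ and put
$$
\mathcal C=\{(W,x)\in\mathcal W\times\R^R:\langle W,Q(x)\rangle\leq0\}.
$$
A superscript $+$ denotes one-point compactification. All sets below are semialgebraic, so their compactifications are finite complexes.

Over $\{Q\neq0\}$, the fibers of $\mathcal C\to\R^R$ are closed half-spaces, which have no cohomology with compact supports. Hence the inclusion
$$
\Sigma^{n_1+1}Z=(\mathcal W\times\{Q=0\})^+\subset\mathcal C^+
$$
is a stable equivalence.

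Now project to $\mathcal W$. The quadratic form $\langle W,Q(\cdot)\rangle$ has positive index $m\operatorname{rank}W$. The fiber over $W$ therefore retracts properly onto the sum of the nonpositive eigenspaces, which has dimension $R-m\operatorname{rank}W$. Let $\mathcal C_j$ be the part of $\mathcal C$ over the matrices of rank at most $j$. Then $\mathcal C_0^+=S^R$. By the Leray spectral sequence with compact supports, $\mathcal C^+/\mathcal C_1^+$ has no cohomology above degree $R-2m+n_1$.

Let $Z_1\subset\mathcal W$ be the set of matrices $\alpha\beta^T$ with $|\alpha|=|\beta|=1$. Over $Z_1$, the positive eigenspaces form $m$ copies of the pullback of the tautological line bundle under $W\mapsto[\alpha]\in\R P^{r-1}$. This bundle is trivial. Indeed, $2^r$ divides $m$, so Clifford multiplication provides a nonsingular bilinear map $\R^r\times\R^m\to\R^m$. The complementary bundle is then stably trivial, and stably
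$$
\mathcal C_1^+/\mathcal C_0^+\simeq\Sigma^{R-m+1}(Z_1)_+,
$$
where $(Z_1)_+$ is $Z_1$ with a disjoint base point.

This space is $(R-m)$-connected and has dimension at most $R-m+n_1<R$. So the stable connecting maps
$$
\mathcal C_1^+/\mathcal C_0^+\to\Sigma\mathcal C_0^+,\qquad\mathcal C^+/\mathcal C_1^+\to\Sigma\mathcal C_1^+
$$
are null, since in each case the connectivity of the target exceeds the cohomological dimension of the source. Hence $\Sigma^{R-m+1}Z_1$ is a stable retract of $\Sigma^{n_1+1}Z$.

It remains to show that $K$ is a homotopy retract of $Z_1$. If $\alpha\beta^T\in Z_1$, then $\alpha$ is supported in some $J_j$. So $\alpha\beta^T\mapsto(\alpha_i^2)_i$ maps $Z_1$ to $K$, in barycentric coordinates. Conversely, for $t\in K$ put
$$
\alpha_i=\Bigl(t_i-\frac1{2r}\Bigr)_+,\qquad\beta_j=\Bigl(\frac1{2r}-\sum_{i\notin J_j}t_i\Bigr)_+e_1\in\R^k.
$$
Both $\alpha$ and $\beta$ are nonzero, and $\alpha_i\beta_j\neq0$ forces $i\in J_j$. Normalizing them gives a map $K\to Z_1$. The composite $K\to K$ preserves every simplex, so it is homotopic to the identity.
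\end{proof}

\section{Area minimization of the cones}\label{sec:minimizing}

Let $F$ be one of the solutions in Proposition~\ref{prop:fermat} or Theorem~\ref{thm:transfer}. Its gradient vanishes only at the origin. By Euler's identity, $0$ is a regular value of $F$ on the sphere. So $L=\{F=0\}\cap\Sph^{n-1}$ is a closed embedded minimal hypersurface, and it is smooth by elliptic regularity.

\subsection{Minimization, curvature and density}

\begin{proposition}\label{prop:minimizing}
For large $N$, the cone $\{F=0\}$ is area minimizing and $\sup|A_L|^2\leq CN$. Its density tends to $\sqrt d$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Put $\Phi=|X|F$ and work on the unit sphere, where $\rho\geq1/\Lambda$. We have
\begin{gather*}
\nabla\Phi=\nabla F+FX,\qquad|\nabla\Phi|^2=|\nabla F|^2+(2d+1)F^2,\\
\nabla^2\Phi=\nabla^2F+\nabla F\otimes X+X\otimes\nabla F+F(I-X\otimes X).
\end{gather*}
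The field $\nu'=\nabla\Phi/|\nabla\Phi|$ satisfies
$$
|\nu'-\nu|\leq2|F|/|\nabla F|,\qquad X\cdot\nu'=(d+1)F/|\nabla\Phi|.
$$
Admissibility gives $\|\nabla^2F\|_\op\leq C\Lambda|\nabla F|$, and $|\lambda|\rho^{-2}\leq C\Lambda$. So by \eqref{eq:main},
$$
|\nabla\Phi|\dv\nu'=\Delta\Phi-\nabla^2\Phi(\nu',\nu')=\bigl(n+O(\Lambda)\bigr)F.
$$
Since $\Lambda\leq\sqrt n$, the divergence of $\nu'$ has the sign of $F$.

On the cone, $\nu'$ is the outer unit normal of $E=\{F<0\}$. Let $E'$ be a set of locally finite perimeter that differs from $E$ only in a compact subset of a ball $\Omega$. The origin is removable for the bounded field $\nu'$, so the divergence theorem gives
$$
\operatorname{Per}(E';\Omega)-\operatorname{Per}(E;\Omega)\geq\int_{E\triangle E'}|\dv\nu'|\geq0.
$$
Thus $\partial E$ is area minimizing.

Averaging the admissibility bound for $D\nabla F[v]$ over a Gaussian vector $v$ gives $|\nabla^2F|^2\leq C\rho^{2d-4}/\eps$ in the Hilbert--Schmidt norm. Therefore
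$$
|A_L|^2\leq|\nabla^2F|^2/|\nabla F|^2\leq C\Lambda^2/\eps=CN.
$$

The density $\Theta$ is $\sqrt{2\pi}$ times the Gaussian area of the cone. Applying the Gaussian divergence theorem to $\nu$ on $\{F>0\}$, we get
$$
\Theta=\sqrt{2\pi}\,\E\bigl[(d-\lambda\rho^{-2})F_+/|\nabla F|\bigr].
$$
After division by $\sqrt N$, both $F-S$ and its gradient tend to zero in every Gaussian $L^r$. Also $\E|\nabla S|^2=d\,\E S^2$. By the central limit theorem, $F/|\nabla F|$ converges in law, with bounded moments, to a centered normal variable of variance $1/d$. Hence $\Theta\to\sqrt d$.
\end{proof}

\subsection{The topology of the links}

The segment from $F$ to $S$, respectively to $P_*=p_*+S$, consists of functions without critical points outside the origin. So $L$ is ambient isotopic to the link of that polynomial.

\begin{proof}[Proof of Theorem~\ref{thm:fermat}]
By \cite[Theorems~4.8, 6.6 and~9.1]{Milnor}, the domain $\{S\geq0\}\cap\Sph^{2N-1}$ is the Milnor fiber of $\sum z_i^d$ times an interval, with corners rounded. It is therefore a $(2N-1)$-disk with $(d-1)^N$ handles of index $N-1$. The attaching spheres are unknotted and unlinked by general position. The resulting $N$-disk bundles over $S^{N-1}$ are stably trivial because the domain lies in a sphere, and hence they are trivial. So the boundary is the stated connected sum. Propositions~\ref{prop:fermat} and~\ref{prop:minimizing} give the other assertions.
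\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p_*$ from Proposition~\ref{prop:seed} with $R\equiv n\pmod2$, and let $N=(n-R)/2$. By Theorem~\ref{thm:transfer} and Proposition~\ref{prop:minimizing}, only (a) remains.

Let $g_1,g_2$ be quartics in separate variables. The set $\{g_1+g_2>0\}$ is covered by its open subsets on which $g_1>0$ and $g_2>0$. Shrinking the other variable retracts them onto $\{g_1>0\}$ and $\{g_2>0\}$. Their intersection is $\{g_1>0\}\times\{g_2>0\}$. So the natural map from the join $\{g_1>0\}*\{g_2>0\}$ to $\{g_1+g_2>0\}$ is a homotopy equivalence; this is the real form of the Sebastiani--Thom theorem \cite{ST}.

The set $\{\re\zeta^4>0\}$ is homotopy equivalent to four points. Write $P_*=P'(X')+\re z_N^4$ and $Y=\{P'=1\}$. Then $\Sigma^{N-1}\{p_*>0\}$ is a homotopy retract of $Y$, and
$$
\{P_*\geq0\}\setminus\{0\}\simeq\{P_*>0\}\simeq Y*\{\pm1,\pm i\}.
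$$
This join retracts onto $Y*\{1,i\}=\Sigma Y$. We deform the inclusion of $\Sigma Y$ into the zero set of $P_*$.

Consider the contractible set
$$
\Omega=\{(t,\zeta)\in[0,\infty)\times\C:t^4+\re\zeta^4\geq0\}\setminus\{0\}.
$$
Every path in $\Omega$ with endpoints in $\{t=0\}$ defines a map $\Sigma Y\to\{P_*\geq0\}\setminus\{0\}$, through $(X',t,\zeta)\mapsto(tX',\zeta)$. The inclusion comes from a path joining $(0,1)$ to $(0,i)$. Keeping its endpoints in $\{t=0\}$, we can deform it to
$$
\varphi\longmapsto\bigl((-\cos4\varphi)^{1/4},e^{i\varphi}\bigr),\qquad\pi/8\leq\varphi\leq3\pi/8.
$$
The corresponding map takes values in $\{P_*=0\}\setminus\{0\}\simeq L$. So $\Sigma Y$, and hence $\Sigma^N\{p_*>0\}$, is a homotopy retract of $L$. For large $N$, Proposition~\ref{prop:seed} now gives (a).
\end{proof}

\begin{corollary}[Homology of links]
\textup{(a)} Let $A_1,\ldots,A_k$ be finitely generated abelian groups. In every sufficiently large dimension there is a regular area-minimizing hypercone with link $L$, and an integer $j$, such that $A_i$ is a direct summand of $H_{j+i}(L;\mathbb Z)$ for every $i$.

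\textup{(b)} For every $C>1$ and all sufficiently large even $n$, some regular area-minimizing hypercone in $\R^n$ has a link with total Betti number greater than $C^n$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to a wedge of Moore spaces, and Theorem~\ref{thm:fermat} with $d-1>C^2$.
\end{proof}

\begin{remark}\label{rem:limit}
The principal curvatures of our links are $O(\Lambda)=o(\sqrt n)$. By the Gauss equation the links have positive Ricci curvature, and hence finite fundamental group. So this method cannot remove the suspension from Theorem~\ref{thm:main}, even for $K=S^1$.
\end{remark}

\end{document}
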